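\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bd}{\operatorname{bd}}
\begin{document}
\title{Rate of convergence of the Abelian sandpile to its scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Abelian sandpile formed by $n$ chips placed at the origin of $\Z^d$, $d\geq 2$. Pegden and Smart proved by compactness that it has a scaling limit. We show that the convergence holds at an algebraic rate in every dimension, on the empty background and on every periodic background of height at most $2d-2$. The estimate covers the odometer, the density of chips and, for heights at most $d-1$, the shape of the toppled set. For random backgrounds with a finite range of dependence we obtain the rate $\exp(-c\sqrt{\log n})$. The limit equation is neither convex nor uniformly elliptic, and the proof uses no information on its structure. Two piles are compared by lending the toppling policy of one to the other. The place where this can be done is found by means of auxiliary functions built from shifted copies of the odometers.
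\end{abstract}

{\small \noindent{\bf Keywords:} Abelian sandpile, scaling limit, rate of convergence, least action principle, viscosity solutions.

\noindent{\bf MSC codes:} 60K35, 35B27, 35D40, 35R35}

\section{Introduction}
The Abelian sandpile was introduced by Bak, Tang and Wiesenfeld \cite{BTW} and developed by Dhar \cite{Dhar}. A site of $\Z^d$ holding at least $2d$ chips topples, that is, it sends one chip to each neighbour. If $n$ chips are put at the origin and all unstable sites are toppled, then a fractal pattern of diameter comparable to $n^{1/d}$ appears. The basic problem is to describe this pattern for large $n$.

Three lines of work address this problem. The first one uses discrete potential theory and the least action principle \cite{LP}, \cite{FLP}. It provides inner and outer bounds of order $n^{1/d}$ for the toppled set, but the constants in the two bounds differ.

The second line is based on viscosity solutions. Pegden and Smart \cite{PS} proved that the rescaled odometer, which counts the topplings, converges, and that the rescaled pile converges weakly-$*$. Levine, Pegden and Smart \cite{LPS1}, \cite{LPS2} described the limit equation for $d=2$ in terms of an Apollonian circle packing. Bou-Rabee \cite{BR} proved convergence for stationary ergodic initial states. None of these convergence theorems gives a rate.

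The third line is quantitative. Pegden and Smart \cite{PS2} obtained error bounds for some planar problems whose limits are explicit and piecewise quadratic. No such description of the limit is available for the single source pile. For uniformly elliptic equations there is a general theory, due to Caffarelli and Souganidis \cite{CS1}, \cite{CS2} and to Armstrong and Smart \cite{AS}. It does not apply here: by \cite{LPS2}, already for $d=2$ the sandpile equation is nonconvex and its ellipticity degenerates. To the best of our knowledge, no rate of convergence for the single source pile has been proved in any dimension $d\geq2$.

Our main result is the rate $n^{-\gamma}$, with an explicit $\gamma=\gamma(d)>0$, for the classical sandpile and for periodic backgrounds. As corollaries we obtain algebraic rates for the density of chips and for the shape of the classical pile. We also treat random backgrounds with a finite range of dependence. In that case we fall short of an algebraic rate and prove the rate $\exp(-c\sqrt{\log n})$.

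The plan of the proof loosely resembles that in the work of Averboukh \cite{Av} on the deterministic limit of mean field games. There the optimal control of each prelimit game is lent to an auxiliary system, the two systems are shown to stay close, and the limit is taken along the auxiliary objects. The resemblance appears at two points. First, the least action principle makes the sandpile a control problem, and we compare two piles by lending the toppling policy of one to the other. For sandpiles this local transplantation is due to Pegden and Smart \cite{PS}. It needs a ball on which one odometer lies below a paraboloid, and a ball on which the other lies above a strictly more convex paraboloid. Second, a rate requires these balls to have polynomial size, whereas the theorem on sums \cite{CIL} says nothing about their size. We therefore replace each odometer by a sequence of auxiliary functions. Each of them is a maximum of shifted and tilted copies of the previous one, so it carries only policies borrowed from the original pile. We estimate its distance from the original function and pass to the limit in the auxiliary functions only.

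Several other ingredients have known sources. Testing by paraboloids on balls of a fixed radius comes from \cite{CS1}. Lemmas \ref{lm_gain} and \ref{lm_thick} are arguments of Alexandrov--Bakelman--Pucci type. The pointwise bound in Lemma \ref{lm_loss} is a standard property of monotone maps (cf. \cite{BJR}). In the random case we track a product of two contact densities across scales, as is done for related quantities in \cite{CS2}.

Section \ref{sect_prelim} fixes the notation and recalls the facts we need. Section \ref{sect_main} states the results, and Section \ref{sect_bounds} gives uniform bounds for odometers. The auxiliary functions are constructed in Section \ref{sect_aux}. Section \ref{sect_sep} is devoted to borrowed toppling policies. The two tools are combined in Section \ref{sect_distance} to estimate the distance between two odometers. The proofs are completed in Section \ref{sect_limit}.

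\section{Preliminaries}\label{sect_prelim}
\subsection{Main notation}
Throughout, $d\geq2$. We write $B_r(x)$ for the closed Euclidean ball, $B_r\triangleq B_r(0)$, and $\BB_r(x)\triangleq B_r(x)\cap\Z^d$. The Lebesgue measure of a set $S$ is $|S|$, and $\partial F$ is the subdifferential of a convex function $F$. Unless stated otherwise, matrices are symmetric. They are ordered as quadratic forms, and $\|\cdot\|$ is the operator norm.

For $D\subset\Z^d$, let $\bd D$ be the set of sites outside $D$ that have a neighbour in $D$, and let $\overline D\triangleq D\cup\bd D$. The number of neighbours of $x$ in $D$ is $\deg_D(x)$. The lattice Laplacian is
$$\Delta u(x)\triangleq\sum_{y\sim x}(u(y)-u(x)).$$
On a quadratic polynomial it equals the trace of the Hessian. The Laplacian on $\R^d$ is denoted by $\Delta_c$.

A matrix $X$ \emph{touches} a function $f$ \emph{from above at $x$ at scale $\rho$} if, for some $p\in\R^d$,
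$$f(x+z)\leq f(x)+\langle p,z\rangle+\tfrac12\langle Xz,z\rangle\quad\text{for all }z\in B_\rho.$$
Touching from below is defined by the opposite inequality.

The positive constants $C$, $c$ may change from line to line. They depend only on $d$ and, when (A1) or (A2) below is assumed, on $\ell_0$. The words ``small'' and ``large'' refer to thresholds with the same dependence.

\subsection{The Abelian sandpile}
A \emph{background} is a function $\eta:\Z^d\to\{0,\ldots,2d-2\}$. Add $n$ chips at the origin and topple until every site is stable. The \emph{odometer} $v_n(x)=v_n[\eta](x)$ is the number of topplings at $x$. It does not depend on their order. The final configuration is
$$s_n\triangleq\eta+n\mathbf 1_{\{0\}}+\Delta v_n,\qquad 0\leq s_n\leq 2d-1.$$
We use the following known facts.
\begin{itemize}
\item[(F1)] (Least action principle \cite{FLP}.) If $u:\Z^d\to\{0,1,2,\ldots\}$ satisfies $\eta+n\mathbf 1_{\{0\}}+\Delta u\leq2d-1$, then $u\geq v_n$.
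\item[(F2)] There is $R_0=R_0(d)\geq1$ such that $v_n$ and $\Delta v_n$ vanish outside $B_{R_0n^{1/d}}$. This is proved in \cite{FLP} for $\eta\equiv2d-2$, and the general case follows from (F1).
\item[(F3)] (See \cite[Chapter 4]{LL}.) Let $\Phi(x)$ equal $-\frac1{2\pi}\log|x|$ if $d=2$, and $\frac{|x|^{2-d}}{d(d-2)|B_1|}$ if $d\geq3$. There is $G:\Z^d\to\R$ with $\Delta G=-\mathbf 1_{\{0\}}$ and $|G(x)-\Phi(x)|\leq C|x|^{-d}$ for $x\neq0$.
\item[(F4)] (Harnack inequality \cite[Chapter 6]{LL}.) If $\ell\geq1$, $f\geq0$ on $\overline{\BB_{4\ell}(x)}$ and $\Delta f=0$ on $\BB_{4\ell}(x)$, then $f(x)\leq Cf(y)$ for all $y\in\BB_\ell(x)$.
\end{itemize}

Put $h\triangleq n^{-1/d}$. For $x\in h\Z^d$, let $G^h(x)\triangleq h^{2-d}G(x/h)$ if $d\geq3$, and $G^h(x)\triangleq G(x/h)-\frac1{2\pi}\log h$ if $d=2$. By (F3),
\begin{equation}\label{green}
|G^h(x)-\Phi(x)|\leq Ch^2|x|^{-d},\qquad x\neq0.
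\end{equation}
The rescaled odometer and its regular part are
$$V_n(x)\triangleq h^2v_n(x/h),\qquad W_n(x)\triangleq V_n(x)-G^h(x),\qquad x\in h\Z^d.$$

\subsection{Stabilizing and recurrent policies}
We regard an integer-valued function as a toppling policy. The second condition in the next definition is Dhar's criterion of recurrence \cite{Dhar}.

\begin{definition}
Let $D\subset\Z^d$ be finite. A function $u:\overline D\to\Z$ is \emph{stabilizing} in $D$ if $\eta+\Delta u\leq2d-1$ on $D$. A function $w:\overline D\to\Z$ is \emph{recurrent} in $D$ if every nonempty $U\subset D$ contains a site $x$ with $\eta(x)+\Delta w(x)\geq\deg_U(x)$.
\end{definition}
Both properties pass to subsets of $D$. They are preserved when a linear function with integer coefficients is added. Taking $U=\{x\}$, we see that a recurrent function satisfies $\Delta w\geq-\eta$ on $D$.

\begin{proposition}\label{pr_comp}
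\begin{enumerate}
\item If $u$ is stabilizing and $w$ is recurrent in $D$, then the minimum of $u-w$ over $\overline D$ is attained on $\bd D$.
\item If $D$ is finite and $0\notin D$, then $v_n$ is stabilizing in $D$. If, in addition, $v_n>0$ on $D$, then $v_n$ is recurrent in $D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that the set $U$ of minimum points of $u-w$ lies in $D$. The functions are integer-valued, so $\Delta(u-w)\geq2d-\deg_U$ on $U$. At a site of $U$ with $\eta+\Delta w\geq\deg_U$ we get $\eta+\Delta u\geq2d$, a contradiction.

In the second statement only recurrence needs a proof. Suppose that $s_n<\deg_U$ on a nonempty set $U\subset D$. Then $v_n-\mathbf 1_U$ is nonnegative and produces the configuration $s_n-\Delta\mathbf 1_U$. This equals $s_n+2d-\deg_U\leq2d-1$ on $U$, and it is at most $s_n$ elsewhere. This contradicts (F1).
\end{proof}

For a matrix $A$ and $R\geq1$ we introduce two subsets of $\Z^d$.
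\begin{itemize}
\item $x\in\cR_\eta(A,R)$ if there exist $w$ recurrent in $\BB_R(x)$ and a quadratic polynomial $P$ with Hessian $A$ such that $w\leq P$ on $\overline{\BB_R(x)}$ and $w(x)=P(x)$.
\item $x\in\cS_\eta(A,R)$ if there exist $u$ stabilizing in $\BB_R(x)$ and a quadratic polynomial $P$ with Hessian $A$ such that $u\geq P$ on $\overline{\BB_R(x)}$ and $u(x)=P(x)$.
\end{itemize}
Both sets shrink as $R$ grows. As $A$ grows, $\cR_\eta$ grows and $\cS_\eta$ shrinks. Whether $x$ belongs to these sets depends only on the values of $\eta$ on $\BB_R(x)$. The sets are translated together with $\eta$.

\begin{definition}\label{def_sep}
A pair of backgrounds $(\eta,\eta')$ is \emph{$(\delta,N)$-separated} if the following holds with $R=N^{1/(2d)}$. Whenever $\|X\|,\|Y\|\leq1/\delta$ and $X+\delta I\leq Y$, at least one of the sets $\cR_\eta(X,R)$, $\cS_{\eta'}(Y,R)$ does not meet $B_N$.
\end{definition}

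\section{Main result}\label{sect_main}
We assume that the background satisfies one of the following conditions with some integer $\ell_0\geq1$.
\begin{itemize}
\item[(A1)] $\eta$ is periodic with respect to $\ell_0\Z^d$.
\item[(A2)] $\eta$ is random, its law is invariant under the translations of $\Z^d$, and its restrictions to any two sets at distance greater than $\ell_0$ are independent.
\end{itemize}
The classical sandpile is the case $\eta\equiv0$ of (A1).

\begin{theorem}\label{th_main}
Assume (A1) or (A2). Then there is a nonrandom Lipschitz function $W:\R^d\to\R$ such that the inequality
\begin{equation}\label{main}
\sup_{x\in h\Z^d}|W_n(x)-W(x)|\leq\varepsilon_n
\end{equation}
holds for every $n\geq1$ in the following sense:
\begin{enumerate}
\item under (A1), with $\varepsilon_n=Cn^{-\gamma}$, where $\gamma=1/(300d^3)$;
\item under (A2), with $\varepsilon_n=C\exp(-c\sqrt{\log n})$ and with probability at least $1-C\exp(-n^{1/5})$.
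\end{enumerate}
\end{theorem}

Put $V\triangleq\Phi+W$. By (\ref{green}) and (\ref{main}), $|V_n-V|\leq\varepsilon_n+Ch^2|x|^{-d}$ on $h\Z^d\setminus\{0\}$. For $\eta\equiv0$, the function $V$ is the limit found in \cite{PS}.

\begin{corollary}\label{cor_density}
The distribution $s\triangleq\Delta_cW$ is a bounded function with compact support. If (\ref{main}) holds, then, for every bounded Lipschitz function $\varphi$,
$$\Bigl|\frac1n\sum_{x\in\Z^d}(s_n(x)-\eta(x))\varphi(hx)-\int_{\R^d}s\varphi\,dx\Bigr|\leq C\sqrt{\varepsilon_n}\,(\|\varphi\|_\infty+\operatorname{Lip}\varphi).$$
\end{corollary}

\begin{corollary}\label{cor_shape}
Assume in addition that $\eta\leq d-1$ and $n\geq2d$. If (\ref{main}) holds, then the Hausdorff distance between the sets
$$T_n\triangleq\{x\in h\Z^d:V_n(x)>0\},\qquad T\triangleq\{x\neq0:V(x)>0\}$$
is at most $C\sqrt{\varepsilon_n}$. In particular, the toppled set of the classical sandpile has radius $r_dn^{1/d}+O(n^{1/d-\gamma/2})$, where $r_d=\sup_{x\in T}|x|$.
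\end{corollary}

\begin{remark}
We have not tried to optimize $\gamma$. The proof does not use the qualitative convergence theorems of \cite{PS}, \cite{BR}.
\end{remark}

\section{Uniform bounds for odometers}\label{sect_bounds}
\begin{lemma}\label{lm_bounds}
For every background and every $n\geq1$, the function $W_n$ has a $C$-Lipschitz extension to $\R^d$, which we also denote by $W_n$. It satisfies
\begin{gather}
|W_n|\leq C\text{ on }B_{3R_0},\qquad|\Phi+W_n|\leq Ch\text{ for }|x|\geq2R_0,\label{bounds1}\\
|\Phi+W_n-V_n|\leq Ch^2|x|^{-d}\text{ on }h\Z^d\setminus\{0\}.\label{bounds2}
\end{gather}
\end{lemma}
\begin{proof}
Put $f_n(y)\triangleq(s_n-\eta)(y/h)$ for $y\in h\Z^d$. Then $|f_n|\leq2d$, $f_n$ vanishes outside $B_{R_0}$, and $h^d\sum_yf_n(y)=1$. Since $v_n$ has finite support, $v_n=-G*\Delta v_n$. After rescaling this reads
$$W_n(x)=-h^d\sum_{y\in h\Z^d}G^h(x-y)f_n(y).$$
By (F3), the sum of $h^d|G^h|$ over the lattice points of $B_{4R_0}$ is at most $C$. Moreover, $|G^h(y')-G^h(y)|\leq Ch(h+|y|)^{1-d}$ for neighbouring lattice points $y$, $y'$. Hence $W_n$ is bounded on $B_{3R_0}$ and $C$-Lipschitz on $h\Z^d$. We extend it with the same Lipschitz constant. Inequality (\ref{bounds2}) is (\ref{green}). If $|x|\geq2R_0$, we round the coordinates of $x$ away from zero to get a lattice point at which $V_n=0$. The second bound in (\ref{bounds1}) then follows from (\ref{bounds2}).
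\end{proof}

\section{Auxiliary convex functions}\label{sect_aux}
This section does not refer to sandpiles. Its goal is Proposition \ref{pr_touch}. Put
$$\alpha\triangleq\frac1{3(d+1)}.$$
We denote by $\M[f]$ the mean value of a function $f(z)$ over $B_3\subset\R^d$. Let $\Pi$ be the orthogonal projection of $L^2(B_3)$ onto the affine functions. It acts on vector fields componentwise.

The first lemma bounds the cost of a small change of scale by the distance of the gradient from affine maps.

\begin{lemma}\label{lm_loss}
Let $H$ be a convex function with $0\leq H(z)\leq|z|^2$ on $\R^d$, and let $g$ be a Borel selection of $\partial H$. Then $|g(z)|\leq4|z|$. Further, let
$$\theta\triangleq\M[|g-\Pi g|]^{1/(d+1)},\qquad\rho\in(0,1],\qquad a\triangleq1+\rho.$$
Then the function $J(z)\triangleq a^{-2}H(az)-H(z)$ satisfies
$$\sup_{B_1}|J|+\M[|J|]\leq C\rho(\theta+\rho).$$
\end{lemma}
\begin{proof}
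We have $\langle g(z),y\rangle\leq H(z+y)\leq4|z|^2$ whenever $|y|=|z|$, and $g(0)=0$. This proves the first claim.

Write $\Pi g(z)=b+Lz$, where $L$ need not be symmetric, and put $e\triangleq g-\Pi g$. Then $\|L\|\leq C$, $\theta\leq C$, and $|e|\leq C$ on $B_6$. Let $z\in B_2$, $|\nu|=1$, $t\in(0,1/2]$. Since $g$ is monotone,
$$\langle e(z),z'-z\rangle\leq\langle e(z'),z'-z\rangle+C|z'-z|^2.$$
Averaging over $z'\in B_t(z+t\nu)\subset B_3$, we get $\langle e(z),\nu\rangle\leq C(\theta^{d+1}t^{-d}+t)$. Take $t=c\theta$, or let $t\to0$ if $\theta=0$. This gives $|e|\leq C\theta$ on $B_2$. In particular, $|b|=|e(0)|\leq C\theta$.

Integration of $g$ along rays yields $H(z)=\langle b,z\rangle+\frac12\langle Lz,z\rangle+\int_0^1\langle e(\tau z),z\rangle d\tau$. Therefore,
$$J(z)=(a^{-1}-1)\langle b,z\rangle+(a^{-2}-1)\int_0^1\langle e(\tau z),z\rangle d\tau+a^{-2}\int_1^a\langle e(\tau z),z\rangle d\tau.$$
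For $z\in B_1$ each term is at most $C\rho\theta$ in absolute value. To bound $\M[|J|]$, note that $\M[|e(\tau z)|]$ is at most $C\theta$ for $\tau\leq2/3$, at most $C\theta^{d+1}\leq C\theta$ for $2/3\leq\tau\leq1$, and at most $C(\theta+\rho)$ for $1\leq\tau\leq a$.
\end{proof}

The second lemma shows that the same distance produces a gain.

\begin{lemma}\label{lm_gain}
Let $g:B_3\to[-12,12]$ be Borel, and let $\beta\triangleq\M[|g-\Pi g|]$. Let $D\geq0$ be a convex function on $\R^{d+1}$ such that $|\partial D(S)|\geq m|S|$ for all compact $S\subset B_3\times[-12,12]$. Then
$$\M[D(z,g(z))]\geq c\,(m\beta^2)^{1/(d+1)}.$$
\end{lemma}
\begin{proof}
Denote the left-hand side by $\mu$ and assume that $\beta>0$. Put $e\triangleq g-\Pi g$ and $k\triangleq\operatorname{sign}e-\Pi(\operatorname{sign}e)$. Then $|k|\leq C$, the functions $e$ and $k$ are orthogonal to affine functions, and $\M[ek]=\beta$.

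If $y\in\R^d$ and $t\in\R$ are small, the weight $1+\langle y,z\rangle+tk(z)$ has mean $1$ and takes values in $[0,2]$. With this weight the barycentre of $(z,g(z))$ is
$$\bigl(c_dy,\ \Pi g(c_dy)+t\beta\bigr),\qquad c_d\triangleq\M[z_1^2].$$
These barycentres lie in $B_3\times[-12,12]$, and $D\leq2\mu$ at each of them by Jensen's inequality.

Apply the shear $(z,t)\mapsto(z,t-\Pi g(z))$. It preserves the volumes of sets and of their subdifferential images. In the new coordinates the barycentres cover a cylinder $\{|z|\leq2c,\ |t|\leq2c\beta\}$, on which $0\leq D\leq2\mu$. On $S\triangleq\{|z|\leq c,\ |t|\leq c\beta\}$, every subgradient $(q,q')\in\R^d\times\R$ of $D$ therefore satisfies $|q|\leq C\mu$ and $|q'|\leq C\mu/\beta$. Thus $cm\beta\leq|\partial D(S)|\leq C\mu^{d+1}/\beta$.
\end{proof}

Let $F:\R^d\to\R$ be convex. We call $x$ a \emph{contact point} of $F$ if, for some $p$,
$$F(x+z)\leq F(x)+\langle p,z\rangle+|z|^2\quad\text{for all }z\in\R^d.$$
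In this case $F$ is differentiable at $x$ and $p=\nabla F(x)$. By the first claim of Lemma \ref{lm_loss}, $\nabla F$ is $4$-Lipschitz on the set of contact points. Put
$$\mathcal A_\rho F(x)\triangleq\rho^{-2}\M[F(x+\rho z)-F(x)].$$
This quantity is nonnegative, and it is at most $9$ at contact points.

Fix a set of matrices $\mathcal K$ and $\lambda\in(0,1]$. We write $F\in\mathcal P(\rho,r,\omega)$ if the following holds. For each contact point $x\in B_r$ of $F$ and each $X$ touching $F$ from above at $x$ at scale $\rho$, there is $Z\in\mathcal K$ with
$$Z\leq X+(\omega+\lambda\mathcal A_\rho F(x))I.$$
This property is stronger for smaller $\rho$, apart from the change in $\mathcal A_\rho$. The next lemma lowers $\rho$ by modifying $F$.

\begin{lemma}\label{lm_step}
Let $\rho>0$ be small, $a\triangleq1+\rho$, and $r\in[1/2,1]$. Let $F\in\mathcal P(a\rho,r,\omega)$ satisfy $|F(x)|\leq(1+|x|)^2$. Then there is a convex function $\widetilde F$ such that
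\begin{gather*}
|\widetilde F(x)-F(x)|\leq C\rho^{1+\alpha}(1+|x|),\qquad x\in\R^d,\\
\widetilde F\in\mathcal P\bigl(\rho,\ r-\sqrt d\,\rho^{1+\alpha},\ \omega+C\rho^{1+2\alpha}/\lambda\bigr).
\end{gather*}
\end{lemma}
\begin{proof}
\emph{Construction.} The $i$-th partial derivative of $F$ is $4$-Lipschitz and bounded by $C$ on the set of contact points in $B_1$. Extend it to a $4$-Lipschitz function $\Gamma_i$ on $\R^d$, taking $\Gamma_i=0$ if there are no such points. Put
$$E_i\triangleq\{(x,t)\in B_2\times\R:|t-\Gamma_i(x)|\leq(24+4\sqrt d)\rho\}.$$
This set lies in a ball of radius $C$ about the origin, and $|E_i|=C\rho$.

Let $\Xi\subset\R^{d+1}$ be the closed ball of radius $\rho^\alpha$ about the origin. By Brenier's theorem \cite{Brenier}, there is a convex function $\psi_i$ on $\Xi$ whose gradient pushes the uniform distribution on $\Xi$ forward to the uniform distribution on $E_i$. It is $C$-Lipschitz, and we normalize it by $\psi_i(0)=0$. Put
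$$\Psi_i(\zeta)\triangleq\max_{\xi\in\Xi}\,[\langle\xi,\zeta\rangle-\psi_i(\xi)],\qquad\zeta\in\R^{d+1}.$$
Since $\xi\in\partial\Psi_i(\nabla\psi_i(\xi))$ for almost every $\xi\in\Xi$, each compact set $S\subset E_i$ satisfies
\begin{equation}\label{MA}
|\partial\Psi_i(S)|\geq m|S|,\qquad m\triangleq\frac{|\Xi|}{|E_i|},\qquad m^{1/(d+1)}=c\rho^{-2\alpha}.
\end{equation}
For $\xi=(\xi_1,\ldots,\xi_d)\in\Xi^d$, write $\xi_i=(q_i,y_i)\in\R^d\times\R$ and $y=(y_1,\ldots,y_d)$. Define
$$F_\xi(x)\triangleq F(x+\rho y)+\rho\sum_{i=1}^d[\langle q_i,x\rangle-\psi_i(\xi_i)],\qquad\widetilde F\triangleq\max_{\xi\in\Xi^d}F_\xi.$$
The function $\widetilde F$ is convex. The bound for $\widetilde F-F$ holds because $F$ is $C(1+|x|)$-Lipschitz on $B_1(x)$ and $|\psi_i|\leq C\rho^\alpha$.

\emph{Passing to a shifted copy.} Let $x$ be a contact point of $\widetilde F$ with $|x|\leq r-\sqrt d\rho^{1+\alpha}$, and let $X$ touch $\widetilde F$ from above at $x$ at scale $\rho$. Choose $\xi^*$ with $F_{\xi^*}(x)=\widetilde F(x)$, and put $x^*\triangleq x+\rho y^*\in B_r$. Since $F_{\xi^*}\leq\widetilde F$, the point $x^*$ is a contact point of $F$, and $X$ touches $F$ from above at $x^*$ at scale $\rho$. Put $p^*\triangleq\nabla F(x^*)$ and
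$$H(z)\triangleq\rho^{-2}[F(x^*+\rho z)-F(x^*)-\rho\langle p^*,z\rangle].$$
Then $0\leq H(z)\leq|z|^2$ on $\R^d$, and $H(z)\leq\frac12\langle Xz,z\rangle$ on $B_1$.

Let $g$, $\theta$, $J$ be as in Lemma \ref{lm_loss}. For $1\leq|z|\leq a$ we have
$$H(z)=a^2[H(z/a)+J(z/a)]\leq\tfrac12\langle Xz,z\rangle+C\rho(\theta+\rho)|z|^2.$$
Hence $X+C\rho(\theta+\rho)I$ touches $F$ from above at $x^*$ at scale $a\rho$. Also, $\mathcal A_{a\rho}F(x^*)=\M[H+J]$. By the assumption on $F$, there is $Z\in\mathcal K$ with
\begin{equation}\label{loss}
Z\leq X+\bigl(\omega+\lambda\M[H]+C\rho(\theta+\rho)\bigr)I.
\end{equation}

\emph{Gain from the other copies.} Let $x'\in\R^d$ and $p\in\partial F(x'+\rho y^*)$. For each $\xi\in\Xi^d$,
$$F_\xi(x')-F_{\xi^*}(x')\geq\rho\sum_{i=1}^d\bigl[\langle\xi_i-\xi_i^*,(x',p_i)\rangle-\psi_i(\xi_i)+\psi_i(\xi_i^*)\bigr].$$
Maximizing over $\xi$, we obtain
\begin{equation}\label{fenchel}
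\widetilde F(x')\geq F_{\xi^*}(x')+\rho\sum_{i=1}^dD_i(x',p_i),
\end{equation}
where $D_i(\zeta)\triangleq\Psi_i(\zeta)+\psi_i(\xi_i^*)-\langle\xi_i^*,\zeta\rangle\geq0$. Put
$$\widehat D_i(z,t)\triangleq\rho^{-2}D_i(x+\rho z,p_i^*+\rho t).$$
Use (\ref{fenchel}) with $x'=x+\rho z$ and $p=p^*+\rho g(z)$, and average over $z\in B_3$. This gives
$$\mathcal A_\rho\widetilde F(x)\geq\M[H]+\rho\sum_{i=1}^d\M[\widehat D_i(z,g_i(z))].$$
We have $p_i^*=\Gamma_i(x^*)$ and $|x-x^*|\leq\sqrt d\rho$. Thus $(x+\rho z,p_i^*+\rho t)\in E_i$ whenever $|z|\leq3$ and $|t|\leq12$. The rescaling changes the volumes of sets and of their subdifferential images by the same factor. By (\ref{MA}), $\widehat D_i$ therefore satisfies the assumption of Lemma \ref{lm_gain} with the constant $m$. For some $i$ we have $\M[|g_i-\Pi g_i|]\geq\theta^{d+1}/d$. Consequently,
\begin{equation}\label{gain}
\mathcal A_\rho\widetilde F(x)\geq\M[H]+c\rho^{1-2\alpha}\theta^2.
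\end{equation}
It remains to combine (\ref{loss}) and (\ref{gain}) with the inequality
$$C\rho(\theta+\rho)-c\lambda\rho^{1-2\alpha}\theta^2\leq C\rho^{1+2\alpha}/\lambda.\qedhere$$
\end{proof}

\begin{proposition}\label{pr_convex}
Let $F^1,F^2\geq0$ be convex functions on $\R^d$ with $F^1(x)+F^2(x)\leq\frac b2|x|^2$, where $b\in[0,1]$. For every small $\rho>0$ there exist points $x_1,x_2\in B_1$ and matrices $X_1,X_2$ such that $X_j$ touches $F^j$ from above at $x_j$ at scale $\rho$, and
$$X_1+X_2\leq(b+C\rho^\alpha)I.$$
\end{proposition}
\begin{proof}
Put $\lambda\triangleq\rho^\alpha$ and $\rho_0\triangleq\rho$, and define $\rho_{k+1}>0$ by $\rho_{k+1}(1+\rho_{k+1})=\rho_k$. Then $\rho_k\to0$. For $\sigma\in\{\alpha,2\alpha\}$,
\begin{equation}\label{sum}
\sum_{k\geq1}\rho_k^{1+\sigma}=\sum_{k\geq1}(\rho_{k-1}-\rho_k)\rho_k^{\sigma-1}\leq2\int_0^\rho t^{\sigma-1}dt=C\rho^\sigma.
\end{equation}
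Fix $j$, and let $\mathcal K=\mathcal K^j$ be the set of matrices that touch $F^j$ from above at scale $\rho$ at some point of $B_1$. Clearly, $F^j_0\triangleq F^j\in\mathcal P(\rho_0,1,0)$. Apply Lemma \ref{lm_step} repeatedly. By (\ref{sum}), its assumptions remain valid at each step if $\rho$ is small. We obtain convex functions $F^j_k$ with
\begin{equation}\label{aux}
F^j_k\in\mathcal P(\rho_k,1/2,C\lambda),\qquad|F^j_k-F^j|\leq C\lambda(1+|x|).
\end{equation}
They converge to a convex function $F^j_\infty$, and $|F^j_k-F^j_\infty|\leq o(1)(1+|x|)$ as $k\to\infty$.

Let $\mu\triangleq C_1\lambda$ with a large constant $C_1$. We may assume that $\mu\leq1/4$. Put
$$\Theta(x)\triangleq F^1_\infty(x)+F^2_\infty(x)-(b/2+\mu)|x|^2.$$
Let $\Sigma$ be the compact set of all global maximum points of the functions $\Theta(x)-\langle\zeta,x\rangle$, $|\zeta|\leq\lambda$. By (\ref{aux}), such points exist for each $\zeta$ and satisfy $\mu|x|^2\leq C\lambda(1+|x|)$. Hence $\Sigma\subset B_{1/4}$ if $C_1$ is large. Each $F^j_\infty$ lies above its supporting planes. Therefore, at $x\in\Sigma$ both functions are differentiable and
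\begin{equation}\label{global}
F^j_\infty(x+z)\leq F^j_\infty(x)+\langle\nabla F^j_\infty(x),z\rangle+\tfrac34|z|^2,\qquad z\in\R^d.
\end{equation}
So $\nabla\Theta$ is Lipschitz on $\Sigma$. It maps $\Sigma$ onto $B_\lambda$, whence $|\Sigma|>0$. By Alexandrov's theorem (see \cite[Appendix]{CIL}), both functions $F^j_\infty$ are twice differentiable at some $x\in\Sigma$. Their Hessians $Y_j\geq0$ at $x$ satisfy $Y_1+Y_2\leq(b+2\mu)I$.

Fix $j$. Let $P$ be the quadratic polynomial with Hessian $Y_j+\mu I\leq2I$ that agrees with $F^j_\infty$ to first order at $x$. For some $\tau>0$, the point $x$ is the only maximum point of $F^j_\infty-P$ on $B_\tau(x)$. Let $x_k$ maximize $F^j_k-P$ on this ball. Then $x_k\to x$. For large $k$, the matrix $Y_j+\mu I$ touches $F^j_k$ from above at $x_k$ at scale $\tau/2\geq\rho_k$. By (\ref{global}), for large $k$ and all $|z|\geq\tau/2$,
$$F^j_k(x_k+z)-F^j_k(x_k)-\langle\nabla P(x_k),z\rangle\leq\tfrac34|z|^2+o(1)(1+|z|)\leq|z|^2.$$
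Thus $x_k\in B_{1/2}$ is a contact point of $F^j_k$, and $\mathcal A_{\rho_k}F^j_k(x_k)\leq9$. Now (\ref{aux}) provides $X_j\in\mathcal K^j$ with $X_j\leq Y_j+C\lambda I$. Adding these inequalities for $j=1,2$ completes the proof.
\end{proof}

\begin{proposition}\label{pr_touch}
Let $\delta>0$ be small. Let $f_1,f_2$ be $\delta^{-1}$-Lipschitz functions on $B_1$ with
$$f_1(0)=f_2(0),\qquad f_1(z)-f_2(z)\leq-\delta|z|^2.$$
Then there exist $z_1,z_2\in B_{1/2}$ and matrices $X,Y$ with
$$\|X\|,\|Y\|\leq2\delta^{-4},\qquad X+\delta I\leq Y,$$
such that, at scale $\delta^{18d+19}$, $X$ touches $f_1$ from above at $z_1$ and $Y$ touches $f_2$ from below at $z_2$.
\end{proposition}
\begin{proof}
Put $\Lambda\triangleq\delta^{-4}$. For $x\in\R^d$, let
$$g_1(x)\triangleq\max_{z\in B_1}[f_1(z)-\Lambda|x-z|^2],\qquad g_2(x)\triangleq\max_{z\in B_1}[-f_2(z)-\Lambda|x-z|^2].$$
The functions $g_j+\Lambda|x|^2$ are convex. Since
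$$f_1(z)-f_2(z')\leq-\delta|z|^2+\delta^{-1}(|x-z|+|x-z'|),$$
Young's inequality gives
$$g_1(x)+g_2(x)\leq\delta^2+\max_{z}\bigl[-\delta|z|^2-\tfrac\Lambda2|x-z|^2\bigr]\leq\delta^2-\tfrac78\delta|x|^2.$$
Also, $g_1(0)+g_2(0)\geq0$. Hence $g_1+g_2+\frac34\delta|x|^2$ attains its global maximum at a point $\bar x$ with $|\bar x|^2\leq8\delta$.

Let $l_j$ be a supporting affine function of $g_j+\Lambda|x|^2$ at $\bar x$, and put
$$F^j(x)\triangleq\frac{16}{\Lambda}\bigl(g_j+\Lambda|\cdot|^2-l_j\bigr)(\bar x+x/8).$$
These functions satisfy the assumptions of Proposition \ref{pr_convex} with $b=1-3\delta/(8\Lambda)$. Apply it with $\rho=\delta^{6/\alpha}=\delta^{18d+18}$. We obtain points $\bar x_j\in B_{1/8}(\bar x)$ such that the matrices $Z_j\triangleq4\Lambda X_j-2\Lambda I$ touch $g_j$ from above at $\bar x_j$ at scale $\rho/8$, and
$$Z_1+Z_2\leq(-\tfrac32\delta+C\delta^2)I\leq-\delta I.$$
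By convexity $X_j\geq0$. So $Z_j\geq-2\Lambda I$, and hence $\|Z_j\|\leq2\Lambda$.

Let $z_j$ realize the maximum in the definition of $g_j(\bar x_j)$. The Lipschitz bound gives $|z_j-\bar x_j|\leq\delta^3$, so $z_j\in B_{1/2}$. For $|z|\leq\rho/8$,
$$f_1(z_1+z)\leq g_1(\bar x_1+z)+\Lambda|\bar x_1-z_1|^2,$$
with equality at $z=0$. Thus $X\triangleq Z_1$ touches $f_1$ from above at $z_1$ at scale $\rho/8\geq\delta^{18d+19}$. In the same way, $Y\triangleq-Z_2$ touches $f_2$ from below at $z_2$.
\end{proof}

\section{Borrowed toppling policies}\label{sect_sep}
The first lemma says that a recurrent policy cannot be used close to a stabilizing policy that is strictly more convex.

\begin{lemma}\label{lm_excl}
There exist $c_0,C_0>0$, depending only on $d$, with the following property. Let $\delta\in(0,1]$, $\|A\|\leq2/\delta$ and $\delta R\geq C_0$. If $x\in\cR_\eta(A,R)$ and $y\in\cS_\eta(A+\delta I,R)$, then $|x-y|>c_0\delta R$.
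\end{lemma}
\begin{proof}
Put $\ell\triangleq c_0\delta R$. We take $c_0$ small and then $C_0$ large, so that $\ell\geq1$ and $5\ell+1\leq R/2$. Suppose that $|x-y|\leq\ell$. Let $(w,P_1)$ and $(u,P_2)$ be the pairs from the definitions of the two sets. The functions $f_1\triangleq P_1-w$ and $f_2\triangleq u-P_2$ are nonnegative, and $f_1(x)=f_2(y)=0$. Moreover, $\Delta f_j\leq C/\delta$ on $\BB_{4\ell}(x)$.

Let $\pi_x$ and $\pi_y$ be the exit distributions from $\BB_{4\ell}(x)$ of the simple random walks started at $x$ and $y$. The expected exit times are at most $C\ell^2$. By optional stopping, $\int f_1d\pi_x$ and $\int f_2d\pi_y$ are at most $C\ell^2/\delta$. By (F4), $\pi_x\leq C\pi_y$. Hence there is a site $z$ with $|z-x|\leq4\ell+1$ and
$$f_1(z)+f_2(z)\leq C\ell^2/\delta=Cc_0^2\delta R^2.$$

Adding the same linear function with integer coefficients to $u$ and $P_2$, we may assume that $|\nabla(P_2-P_1)(z)|\leq\sqrt d$. The set $D\triangleq\BB_{R/2}(z)$ lies in $\BB_R(x)\cap\BB_R(y)$. We have $u-w=P_2-P_1+f_1+f_2$, and the Hessian of $P_2-P_1$ is $\delta I$. Therefore, for $z'\in\bd D$,
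$$(u-w)(z')-(u-w)(z)\geq\delta R^2/8-\sqrt d\,R-Cc_0^2\delta R^2>0.$$
This contradicts Proposition \ref{pr_comp}.
\end{proof}

The next two lemmas are needed only for random backgrounds.

\begin{lemma}\label{lm_thick}
Let $\delta\in(0,1]$, $\|A\|\leq2/\delta$ and $R\geq2$. If $x\in\cS_\eta(A+\delta I,R)$, then $\BB_{R/2}(x)$ contains at least $c\delta^{2d}R^d$ points of $\cS_\eta(A,R/2)$. If $x\in\cR_\eta(A-\delta I,R)$, then it contains at least $c\delta^{2d}R^d$ points of $\cR_\eta(A,R/2)$.
\end{lemma}
\begin{proof}
Assume that $x=0$. Put $f\triangleq u-P+\frac\delta2|z|^2$ in the first case, and $f\triangleq P-w+\frac\delta2|z|^2$ in the second. Then $f(0)=0$, $f(z)\geq\frac\delta2|z|^2$ on $\overline{\BB_R(0)}$, and $\Delta f\leq C/\delta$ on $\BB_R(0)$.

For $|q|\leq\delta R/4$, let $z_q$ minimize $f(z)-\langle q,z\rangle$ over $\overline{\BB_R(0)}$. Then $|z_q|\leq R/2$. Thus $z_q$ belongs to $\cS_\eta(A,R/2)$ in the first case and to $\cR_\eta(A,R/2)$ in the second. If $z_q=z$, then
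$$f(z)-f(z-e_i)\leq q_i\leq f(z+e_i)-f(z),\qquad i=1,\ldots,d,$$
where $e_i$ are the coordinate vectors. The side lengths of this box sum to $\Delta f(z)$, so its volume is at most $(C/\delta)^d$. These boxes cover $B_{\delta R/4}$, which gives the claim.
\end{proof}

\begin{lemma}\label{lm_decay}
Assume (A2). For every small $\delta>0$ there is $R_*$ such that $\delta^{-2}\leq R_*\leq\exp(C\log^2(1/\delta))$ and, whenever $\|A\|\leq1/\delta$,
$$\min\bigl\{\PP(0\in\cR_\eta(A,R_*)),\ \PP(0\in\cS_\eta(A+\delta I,R_*))\bigr\}<\delta^{2d+1}.$$
\end{lemma}
\begin{proof}
Put $p(R)\triangleq\PP(0\in\cR_\eta(A,R))$, $p'(R)\triangleq\PP(0\in\cS_\eta(A+\delta I,R))$ and $K\triangleq\delta^{-5}$. Both $p$ and $p'$ are nonincreasing. We claim that, if $R\geq\delta^{-2}$ and $p(R),p'(R)\geq\delta^{2d+1}$, then
\begin{equation}\label{contraction}
p(KR)\,p'(KR)\leq\tfrac34\,p(R)\,p'(R).
\end{equation}

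Suppose not. Then $p(KR)>\frac34p(R)$ and $p'(KR)>\frac34p'(R)$. Let $Q$ be a lattice cube of diameter at most $c_0\delta KR$ with $\#Q\geq c(\delta^{-4}R)^d$. Denote by $\nu$ and $\nu_1$ the numbers of points of $\cR_\eta(A,R)$ and $\cR_\eta(A,KR)$ in $Q$. Then $\nu_1\leq\nu$ and $\EE\nu_1\geq\frac34\EE\nu$. The events $\{x\in\cR_\eta(A,R)\}$ are independent for sites at distance greater than $2R+\ell_0$. Hence
$$\frac{\operatorname{Var}\nu}{(\EE\nu)^2}\leq\frac{CR^d}{p(R)\,\#Q}\leq C\delta^{2d-1}<\frac18.$$
By the Cauchy--Schwarz inequality,
$$\PP(\nu_1>0)\geq\frac{(\EE\nu_1)^2}{\EE\nu^2}>\frac9{16}\cdot\frac89=\frac12.$$
Likewise, $Q$ meets $\cS_\eta(A+\delta I,KR)$ with probability greater than $1/2$. So, for some background, $Q$ meets both $\cR_\eta(A,KR)$ and $\cS_\eta(A+\delta I,KR)$. This contradicts Lemma \ref{lm_excl} and proves (\ref{contraction}).

Let $k$ be the least integer with $(3/4)^k<\delta^{4d+2}$, and put $R_*\triangleq K^k\delta^{-2}$. If both $p(R_*)$ and $p'(R_*)$ were at least $\delta^{2d+1}$, then $k$ applications of (\ref{contraction}) would give $p(R_*)p'(R_*)<\delta^{4d+2}$, which is absurd. Since $k\leq C\log(1/\delta)$, the bound on $R_*$ follows.
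\end{proof}

Let $c_*>0$ be a small constant, and put
$$\kappa_N\triangleq N^{-1/(300d^2)}\ \text{ under (A1)},\qquad\kappa_N\triangleq\exp(-c_*\sqrt{\log N})\ \text{ under (A2)}.$$

\begin{proposition}\label{pr_sep}
For every large $N$ there is a set of backgrounds $\mathcal G_N$ such that every pair of its elements is $(\kappa_N^{21},N)$-separated. Under (A1), $\mathcal G_N=\{\eta\}$. Under (A2), $\PP(\eta\notin\mathcal G_N)\leq\exp(-N^{1/4})$.
\end{proposition}
\begin{proof}
Let $R\triangleq N^{1/(2d)}$. Assume (A1) and put $\delta\triangleq\kappa_N^{21}$. Then $\delta R\to\infty$ as $N\to\infty$. Let $X,Y$ be as in Definition \ref{def_sep}. The sets $\cR_\eta(X,R)$ and $\cS_\eta(Y,R)\subset\cS_\eta(X+\delta I,R)$ are periodic. If both were nonempty, they would contain points at distance at most $\sqrt d\,\ell_0$. For large $N$ this contradicts Lemma \ref{lm_excl}.

Now assume (A2), and put $\delta\triangleq\kappa_N^{21}/5$ and $\epsilon\triangleq\delta^{2d+1}$. If $c_*$ is small, the radius from Lemma \ref{lm_decay} satisfies $R_*\leq N^{1/(8d)}$. Let $\mathcal N$ be a $\delta$-net of $\{\|A\|\leq1/\delta\}$ with at most $\delta^{-C}$ elements. We say that $A\in\mathcal N$ is of the first type if $\PP(0\in\cR_\eta(A,R_*))<\epsilon$, and of the second type otherwise. In the latter case $\PP(0\in\cS_\eta(A+\delta I,R_*))<\epsilon$. The type depends only on the law of $\eta$. Let $\mathcal G_N$ consist of all backgrounds $\eta$ such that
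\begin{itemize}
\item $\cR_\eta(A-\delta I,R)\cap B_N=\emptyset$ for all $A\in\mathcal N$ of the first type;
\item $\cS_\eta(A+2\delta I,R)\cap B_N=\emptyset$ for all $A\in\mathcal N$ of the second type.
\end{itemize}
If $\|X\|\leq1/(5\delta)$ and $X+5\delta I\leq Y$, choose $A\in\mathcal N$ within distance $\delta$ of $X+2\delta I$. Then $X\leq A-\delta I$ and $A+2\delta I\leq Y$. Hence every pair of elements of $\mathcal G_N$ is $(5\delta,N)$-separated.

Let $A$ be of the first type, and let $x\in\BB_N(0)$. Put $m\triangleq\lceil3R_*\rceil$. Choose a lattice cube $Q\supset\BB_{R/2}(x)$ whose side is a multiple of $m$ and lies between $R$ and $2R$. If $x\in\cR_\eta(A-\delta I,R)$, then, by Lemma \ref{lm_thick}, $Q$ contains at least $c\delta^{2d}R^d\geq2\epsilon\,\#Q$ points of $\cR_\eta(A,R_*)$. So these points make up a fraction at least $2\epsilon$ of one of the $m^d$ residue classes of $Q$ modulo $m$. Within a class, the events $\{y\in\cR_\eta(A,R_*)\}$ are independent and have probability less than $\epsilon$. Hoeffding's inequality yields
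$$\PP(x\in\cR_\eta(A-\delta I,R))\leq m^d\exp(-2\epsilon^2\,\#Q/m^d)\leq CN\exp(-c\epsilon^2N^{3/8}).$$
Matrices of the second type are treated in the same way. Since $1/\delta=N^{o(1)}$, summation over $x$ and $A$ gives the required bound for large $N$.
\end{proof}

\section{Distance between odometers}\label{sect_distance}
\begin{proposition}\label{pr_distance}
Let $\kappa>0$ be small, $N\geq\kappa^{-300d^2}$ and $n,n'\in[N,2N]$. If the pair $(\eta,\eta')$ is $(\kappa^{21},N)$-separated, then
$$W_n[\eta]-W_{n'}[\eta']\leq C\kappa^{1/d}\quad\text{on }\R^d.$$
\end{proposition}
\begin{proof}
In this proof $h\triangleq N^{-1/d}\leq\kappa^{300d}$ and $a\triangleq1+\kappa$. We dilate the second pile slightly, so that it has the stronger singularity at the origin. Put
$$U_1(x)\triangleq(\Phi+W_n[\eta])(x),\qquad U_2(x)\triangleq a^2(\Phi+W_{n'}[\eta'])(x/a).$$
Let $h_1\triangleq n^{-1/d}$ and $h_2\triangleq a(n')^{-1/d}$. Both lie in $[h/2,2h]$. The function $U_j$ approximates the function $\widehat U_j\geq0$ defined on $h_j\Z^d$ by
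$$\widehat U_1(x)\triangleq h_1^2v_n[\eta](x/h_1),\qquad\widehat U_2(x)\triangleq h_2^2v_{n'}[\eta'](x/h_2).$$
Consider
$$\Theta(x)\triangleq U_1(x)-U_2(x)+\kappa|x|^2,\qquad x\in B_{3R_0}\setminus\{0\}.$$
We have $a^2\Phi(x/a)=a^d\Phi(x)+c_a$ with a constant $|c_a|\leq C\kappa$. By Lemma \ref{lm_bounds}, $\Theta+(a^d-1)\Phi$ is $C$-Lipschitz. Hence $\Theta$ attains its maximum at some $x_0\neq0$. If $|x_0|<3R_0$, moving $x_0$ radially outwards shows that $\kappa|x_0|^{1-d}\leq C$. This inequality is trivial if $|x_0|=3R_0$. In particular, $|x_0|\geq c\kappa$. Together with (\ref{bounds2}), this gives the following on the ball $B_{\kappa^3}(x_0)$:
\begin{equation}\label{local}
U_j\text{ is }(C/\kappa)\text{-Lipschitz},\qquad|U_j-\widehat U_j|\leq Ch^2\kappa^{-d}\leq h\ \text{ at points of }h_j\Z^d.
\end{equation}
We claim that
\begin{equation}\label{claim}
\Theta(x_0)\leq(9R_0^2+3)\kappa.
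\end{equation}

Suppose not. By (\ref{local}), $U_2(x_0)\geq-Ch/\kappa\geq-\kappa$, so $U_1(x_0)\geq2\kappa$. Then (\ref{bounds1}) gives $|x_0|<2R_0$. By (\ref{local}), $\widehat U_1>0$ at all lattice points of $B_r(x_0)$, where $r\triangleq\kappa^3$. This ball does not contain the origin. For $z\in B_1$, put
\begin{align*}
f_1(z)&\triangleq r^{-2}[U_1(x_0+rz)-U_1(x_0)+2\kappa r\langle x_0,z\rangle],\\
f_2(z)&\triangleq r^{-2}[U_2(x_0+rz)-U_2(x_0)].
\end{align*}
These functions are $C\kappa^{-4}$-Lipschitz, and $f_1(z)-f_2(z)\leq-\kappa|z|^2$ by the choice of $x_0$. Apply Proposition \ref{pr_touch} with $\delta\triangleq\kappa^5$. We obtain points $\xi_1,\xi_2\in B_{r/2}(x_0)$ and matrices with
$$\|X\|,\|Y\|\leq2\kappa^{-20},\qquad X+\delta I\leq Y.$$
At scale $\rho\triangleq r\delta^{18d+19}=\kappa^{90d+98}$, the matrix $X$ touches $U_1$ from above at $\xi_1$, and $Y$ touches $U_2$ from below at $\xi_2$.

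We now pass to the lattices. Let $P$ be the polynomial with Hessian $X$ that touches $U_1$ at $\xi_1$. Note that $|\nabla P(\xi_1)|\leq C/\kappa$. By (\ref{local}), $\widehat U_1-P\leq h$ on $B_\rho(\xi_1)\cap h_1\Z^d$, and $\widehat U_1-P\geq-Ch/\kappa$ at a lattice point nearest to $\xi_1$. Let $x_1$ maximize
$$\widehat U_1(x)-P(x)-\tfrac\delta8|x-\xi_1|^2$$
over $B_\rho(\xi_1)\cap h_1\Z^d$. Then
$$|x_1-\xi_1|^2\leq Ch\kappa^{-6}\leq\rho^2/16,$$
because $300d-6>180d+196$. Put $R\triangleq N^{1/(2d)}=h^{-1/2}$. We have $(R+1)h_1\leq4\kappa^{150d}\leq\rho/2$. Thus $B_{(R+1)h_1}(x_1)\subset B_\rho(\xi_1)\subset B_r(x_0)$. By Proposition \ref{pr_comp}, $v_n[\eta]$ is recurrent in $\BB_R(x_1/h_1)$. The rescaling preserves Hessians, so
$$x_1/h_1\in\cR_\eta(X+\tfrac\delta4I,R).$$
The same argument for $\widehat U_2$ uses only that $v_{n'}[\eta']$ is stabilizing away from the origin. It gives a point
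$$x_2/h_2\in\cS_{\eta'}(Y-\tfrac\delta4I,R).$$
Both sites have norm at most $C/h\leq N$. The two matrices have norms at most $\kappa^{-21}$, and the second exceeds the first by at least $\frac\delta2I\geq\kappa^{21}I$. This contradicts separation and proves (\ref{claim}).

By Lemma \ref{lm_bounds}, $|a^2W_{n'}(x/a)-W_{n'}(x)|\leq C\kappa$ on $B_{3R_0}$. Hence (\ref{claim}) gives
$$W_n[\eta](x)-W_{n'}[\eta'](x)\leq C\kappa(1+|\Phi(x)|),\qquad0<|x|\leq3R_0.$$
For $|x|\geq\kappa^{1/d}$ the right-hand side is at most $C\kappa^{1/d}$. The Lipschitz bound extends this estimate to $|x|<\kappa^{1/d}$. Outside $B_{3R_0}$ it follows from (\ref{bounds1}).
\end{proof}

\section{Limit odometer}\label{sect_limit}
It remains to sum the estimates over dyadic scales and to derive the corollaries.

\begin{proof}[Proof of Theorem \ref{th_main}]
Put $N_k\triangleq2^k$. Under either assumption, $N\geq\kappa_N^{-300d^2}$ for large $N$. By Propositions \ref{pr_sep} and \ref{pr_distance}, for large $k$,
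\begin{equation}\label{cauchy}
\sup_{\R^d}|W_n[\eta]-W_{n'}[\eta']|\leq C\kappa_{N_k}^{1/d}\quad\text{if }\eta,\eta'\in\mathcal G_{N_k},\ \ n,n'\in[N_k,N_{k+1}].
\end{equation}
For large $k$ the set $\mathcal G_{N_k}\cap\mathcal G_{N_{k+1}}$ is nonempty. Fix a background $\eta_k$ in it, and put $W^k\triangleq W_{N_{k+1}}[\eta_k]$. These functions are nonrandom. Both $\eta_k$ and $\eta_{k+1}$ belong to $\mathcal G_{N_{k+1}}$, so (\ref{cauchy}) gives
$$\sup_{\R^d}|W^{k+1}-W^k|\leq C\kappa_{N_{k+1}}^{1/d}.$$
The right-hand sides are summable. Thus $W^k$ converges uniformly to a $C$-Lipschitz function $W$.

Let $n\in[N_k,N_{k+1})$ and $\eta\in\mathcal G_{N_k}$. Comparing $W_n[\eta]$ with $W^k$ by (\ref{cauchy}), we get
$$\sup_{\R^d}|W_n[\eta]-W|\leq C\sum_{j\geq k}\kappa_{N_j}^{1/d}.$$
Under (A1) this is a geometric series, and its sum is at most $Cn^{-1/(300d^3)}$. Under (A2) the sum is at most $C\exp(-c\sqrt{\log n})$, and
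$$\PP(\eta\notin\mathcal G_{N_k})\leq\exp(-(n/2)^{1/4})\leq C\exp(-n^{1/5}).$$
For the remaining small values of $n$, inequality (\ref{main}) follows from Lemma \ref{lm_bounds} after enlarging $C$.
\end{proof}

In the proofs of the corollaries we may assume that $n$ is large. Then $h=n^{-1/d}$ satisfies $h^{1/d}\leq\varepsilon_n\leq1$.

\begin{proof}[Proof of Corollary \ref{cor_density}]
Let $\Delta^h$ be the Laplacian of $h\Z^d$ divided by $h^2$. Then $\Delta^hW_n=f_n$, where $f_n$ is defined in the proof of Lemma \ref{lm_bounds}. For a smooth function $\varphi$ with compact support,
\begin{equation}\label{parts}
h^d\sum_{x\in h\Z^d}f_n(x)\varphi(x)=h^d\sum_{x\in h\Z^d}W_n(x)\Delta^h\varphi(x).
\end{equation}
Letting $n\to\infty$, we get $|\int W\Delta_c\varphi|\leq2d\int_{B_{R_0}}|\varphi|$. Hence $s$ is bounded and vanishes outside $B_{R_0}$.

Now let $\|\varphi\|_\infty+\operatorname{Lip}\varphi\leq1$. After multiplying by a fixed cut-off function, we may assume that $\varphi$ is supported in $B_{2R_0}$. Let $\varphi_\mu$ be its mollification at scale $\mu\leq1$. Then $|\varphi-\varphi_\mu|\leq C\mu$, and the second and third derivatives of $\varphi_\mu$ are bounded by $C/\mu$ and $C/\mu^2$. By (\ref{main}) and (\ref{parts}) for $\varphi_\mu$, the quantity in the corollary is at most
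$$C(\mu+\varepsilon_n/\mu+h/\mu^2).$$
It remains to take $\mu=\sqrt{\varepsilon_n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_shape}]
By Lemma \ref{lm_bounds}, there is $c_1>0$ such that $T$ contains $B_{2c_1}\setminus\{0\}$ and $T_n$ contains all lattice points with $h^{1/d}\leq|x|\leq2c_1$. Thus every point of $B_{c_1}$ is within distance $Ch^{1/d}$ of both sets. It suffices to consider points outside $B_{c_1}$.

We first prove that the odometer grows quadratically. Let $v_n(x)>0$, and let $R<|x|$ be large. The function
$$u(y)\triangleq\frac12\sum_{i=1}^d(y_i-x_i)(y_i-x_i+1)$$
is integer-valued and nonnegative on $\Z^d$, and $\Delta u=d$. Since $\eta\leq d-1$, it is stabilizing. Put $D\triangleq\BB_R(x)\cap\{v_n>0\}$. We have $u(x)-v_n(x)<0$, so Proposition \ref{pr_comp} provides $y\in\bd D$ with $v_n(y)>u(y)\geq0$. This site lies outside $\BB_R(x)$. Hence $R<|y-x|\leq R+1$ and $v_n(y)\geq R^2/4$. After rescaling,
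\begin{equation}\label{growth}
\max_{B_{2r}(x)\cap h\Z^d}V_n\geq r^2/4\quad\text{if }x\in T_n,\ |x|\geq c_1/2,\ Ch\leq r\leq c_1/8.
\end{equation}
Pass to the limit along a sequence of piles for which (\ref{main}) holds. This gives
\begin{equation}\label{growth2}
\max_{B_{2r}(x)}V\geq r^2/4\quad\text{if }x\in T,\ |x|\geq c_1,\ 0<r\leq c_1/8.
\end{equation}

Outside $B_{c_1/2}$, the function $V$ is $C$-Lipschitz, and $|V_n-V|\leq C\varepsilon_n$ at lattice points. Take $r=C'\sqrt{\varepsilon_n}$ with a large constant $C'$. If $x\in T_n\setminus B_{c_1}$, then (\ref{growth}) gives a point of $T$ within distance $2r$ of $x$. If $x\in T\setminus B_{c_1}$, then (\ref{growth2}) gives a point of $T_n$ within distance $2r+\sqrt d\,h$ of $x$. This proves the bound on the Hausdorff distance, and the formula for the radius follows from it.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S.~N. Armstrong, C.~K. Smart, Quantitative stochastic homogenization of elliptic equations in nondivergence form, Arch. Ration. Mech. Anal. 214 (2014), 867--911.
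\bibitem{Av} Yu. Averboukh, Deterministic limit of mean field games associated with nonlinear Markov processes, arXiv preprint, December 2015.
\bibitem{BTW} P. Bak, C. Tang, K. Wiesenfeld, Self-organized criticality: an explanation of the $1/f$ noise, Phys. Rev. Lett. 59 (1987), 381--384.
\bibitem{BJR} G. Bouchitt\'e, C. Jimenez, M. Rajesh, A new $L^\infty$ estimate in optimal mass transport, Proc. Amer. Math. Soc. 135 (2007), 3525--3535.
\bibitem{BR} A. Bou-Rabee, Convergence of the random Abelian sandpile, Ann. Probab. 49 (2021), 3168--3196.
\bibitem{Brenier} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, Comm. Pure Appl. Math. 44 (1991), 375--417.
\bibitem{CS1} L.~A. Caffarelli, P.~E. Souganidis, A rate of convergence for monotone finite difference approximations to fully nonlinear, uniformly elliptic PDEs, Comm. Pure Appl. Math. 61 (2008), 1--17.
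\bibitem{CS2} L.~A. Caffarelli, P.~E. Souganidis, Rates of convergence for the homogenization of fully nonlinear uniformly elliptic pde in random media, Invent. Math. 180 (2010), 301--360.
\bibitem{CIL} M.~G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.
\bibitem{Dhar} D. Dhar, Self-organized critical state of sandpile automaton models, Phys. Rev. Lett. 64 (1990), 1613--1616.
\bibitem{FLP} A. Fey, L. Levine, Y. Peres, Growth rates and explosions in sandpiles, J. Stat. Phys. 138 (2010), 143--159.
\bibitem{LL} G.~F. Lawler, V. Limic, Random Walk: A Modern Introduction, Cambridge University Press, 2010.
\bibitem{LPS1} L. Levine, W. Pegden, C.~K. Smart, Apollonian structure in the Abelian sandpile, Geom. Funct. Anal. 26 (2016), 306--336.
\bibitem{LPS2} L. Levine, W. Pegden, C.~K. Smart, The Apollonian structure of integer superharmonic matrices, Ann. of Math. 186 (2017), 1--67.
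\bibitem{LP} L. Levine, Y. Peres, Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile, Potential Anal. 30 (2009), 1--27.
\bibitem{PS} W. Pegden, C.~K. Smart, Convergence of the Abelian sandpile, Duke Math. J. 162 (2013), 627--642.
\bibitem{PS2} W. Pegden, C.~K. Smart, Stability of patterns in the Abelian sandpile, Ann. Henri Poincar\'e 21 (2020), 1383--1399.
\end{thebibliography}
\end{document}
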